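# Invariant domains and divergence of approximation methods for the Euler equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Euler equations of an ideal gas in two or more space dimensions. We prove that no approximation method that depends weakly continuously on the initial data converges to an admissible solution for all continuous data. The result covers finite element and finite volume methods of any order that are initialized by projection, as well as artificial viscosity. If the method is stable and consistent with the entropy inequalities, there is a fixed continuous datum, arbitrarily close to a constant state, for which the approximations have two different limit points. Both are continuous solutions that conserve entropy. In particular, invariant domains and discrete entropy inequalities do not make the first-order method of Guermond and Popov convergent.

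## 1. Introduction

This paper asks whether a numerical method for gas dynamics can converge for all reasonable initial data. The equations are

$$\partial_tU+\nabla\cdot f(U)=0,\qquad U=(\rho,\rho u,E),\qquad f(U)=\big(\rho u,\ \rho u\otimes u+pI,\ (E+p)u\big),\tag{1.1}$$

where $p=(\gamma-1)(E-\frac12\rho|u|^2)$ and $\gamma>1$. We use periodic boundary conditions on $\mathbb T^d=(\mathbb R/20\mathbb Z)^d$, $d\ge2$, and the final time $T=\frac13$. These numbers are chosen for convenience.

Guermond and Popov [15] constructed a finite element method that preserves every convex invariant set and satisfies a discrete inequality for every entropy. They showed by an example that invariant domains alone do not give convergence, and identified the entropy inequalities as a further essential requirement. We prove that for (1.1) the two properties together do not suffice, and that changing the scheme cannot help.

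The main results are Theorems 6.2 and 6.3. By Theorem 6.2, for every weakly continuous method there is a continuous datum for which the method does not converge to an admissible solution, even weakly, and even if measure-valued solutions are allowed. By Theorem 6.3, on any shape-regular sequence of meshes there is a continuous datum for which the method of [15] is unstable or has two different limit points. The datum depends on the method, but it is the same on all the meshes of the sequence.

Numerical evidence against convergence was given by Elling [11] and by Fjordholm, Käppeli, Mishra and Tadmor [13]. Bounded entropy stable approximations are known to have subsequences that generate measure-valued solutions [12, 13]. Entropy solutions are not unique in several dimensions [5, 14], and continuous solutions are not unique for certain one-dimensional systems [4]. Nonuniqueness does not settle the question, since a scheme might still select one solution. Failure of selection has been proved for passive scalars in a prescribed velocity field [8]. We know of no earlier proof of divergence for (1.1) with a fixed datum.

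The proof has two parts. First we build a layered gas in which small changes of the initial pressure alone switch on an arbitrarily long chain of acoustic amplifiers. Then we hide these changes from the method by exchanging internal energy for the kinetic energy of a fine shear flow.

Several ideas are borrowed. Oscillating coefficients trap waves as in [2, 18], and parametric resonance destroys uniqueness as in [7]. A transfer from small to large scales is also used in [6]. Evolving gas dynamics in the material variable comes from [3, 17], and the role of oscillating shear flows from [10]. Lemma 2.3 is a variant of the relative entropy method [1, 9].

Solutions and methods are defined in Section 2. The layered gas is described in Section 3 and the background flow in Section 4. Section 5 analyzes the amplifiers, and Section 6 proves the main results.

## 2. Preliminaries

We collect here the notions of solution and of method, and give two examples.

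### 2.1. Admissible and regular solutions

Let $\mathcal A=\{\rho>0,\ p>0\}$, $\Pi=p^{1/\gamma}$ and $K=\Pi/\rho$. The functions $\eta_1=-\Pi$ and $\eta_2=-\rho\log K$ are convex entropies with fluxes $\eta_iu$, and $\eta_2$ has a positive definite Hessian [16].

**Definition 2.1 (Admissible solution).** An admissible solution with datum $U_0$ is the mean $\langle\nu,U\rangle$ of a Young measure $\nu_{t,x}$, supported in a fixed compact subset of $\mathcal A$, such that

$$\partial_t\langle\nu,U\rangle+\nabla\cdot\langle\nu,f\rangle=0,\qquad \partial_t\langle\nu,\eta_i\rangle+\nabla\cdot\langle\nu,\eta_iu\rangle\le0\quad(i=1,2)$$

in the weak sense on $[0,T)\times\mathbb T^d$, with initial values $U_0$ and $\eta_i(U_0)$.

**Definition 2.2 (Regular solution).** A continuous weak solution $\bar U(t,x_1)$ with values in $\mathcal A$ is regular if $\bar u$ and $\bar p$ are Lipschitz, $\bar K$ is locally Lipschitz for $x_1\neq0$, and for $|x_1|\le10$,

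$$|\bar u_1|+|\nabla\bar p|\le C|x_1|,\qquad|\nabla\bar K|\le C|x_1|^{-1}\log(20/|x_1|).$$

**Lemma 2.3.** *A regular solution is the only admissible solution with its initial datum.*

*Proof.* Put $H(\Pi)=\Pi^\gamma/(\gamma-1)$, $w=u-\bar u$, $\Psi=K/\bar K-1-\log(K/\bar K)$ and $\vartheta=c\sin(\pi x_1/20)$. Take $c>0$ so small that $H'(\bar\Pi)\ge\vartheta^2/\bar K$. Let $H(\Pi|\bar\Pi)=H(\Pi)-H(\bar\Pi)-H'(\bar\Pi)(\Pi-\bar\Pi)$ and

$$\mathcal R(t)=\int\big\langle\nu,\ \tfrac12\rho|w|^2+H(\Pi|\bar\Pi)+\vartheta^2\rho\Psi\big\rangle\,dx .$$

The integrand equals

$$E-\rho u\cdot\bar u+\rho\big(\tfrac12|\bar u|^2+\vartheta^2(\log\bar K-1)\big)+\big(H'(\bar\Pi)-\vartheta^2/\bar K\big)\eta_1+\vartheta^2\eta_2+\bar p .$$

All the coefficients are Lipschitz, and those of $\eta_1,\eta_2$ are nonnegative, so they can be used as test functions. Using the equations for $\bar u,\bar p,\bar K$, we bound $\mathcal R(t)$ by the integral over $(0,t)\times\mathbb T^d$ of the $\nu$-average of

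$$-\rho\,w\cdot(w\cdot\nabla)\bar u-(\gamma-1)H(\Pi|\bar\Pi)\nabla\cdot\bar u+\rho\Psi\,u\cdot\nabla\vartheta^2+\rho\Big(1-\frac K{\bar K}\Big)w\cdot\Big(\frac{\nabla\bar p}{\bar\rho}+\vartheta^2\frac{\nabla\bar K}{\bar K}\Big).$$

On the support of $\nu$, $\Psi$ is bounded and comparable to $|K-\bar K|^2$. Hence this expression is at most $C\log(20/|x_1|)$ times the integrand of $\mathcal R$. It is also bounded. Splitting at $|x_1|=\epsilon$ gives $\mathcal R(t)\le C\int_0^t(\mathcal R\log\frac1\epsilon+\epsilon)$, so $\mathcal R(t)\le C\epsilon^{1-Ct}$. Therefore $\mathcal R=0$ for $t<1/C$, and then on $[0,T]$ by iteration. ∎

### 2.2. Approximation methods

Let $U_*$ be the state with $\rho=1$, $u=0$, $p=1/\gamma$. Fix an arbitrarily small $\delta>0$ and set
$$\mathcal B=\{U_0\in C(\mathbb T^d):\|U_0-U_*\|_\infty\le\delta\}.$$
On $\mathcal B$, weak convergence is the same as convergence in $H^{-1}$.

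We measure approximate solutions in the norm $\|\cdot\|_-$ of $H^{-d-1}((0,T)\times\mathbb T^d)$. Convergence in this norm follows from convergence in $L^1$, and from weak convergence of a bounded sequence.

**Definition 2.4 (Method).** A method is a sequence of maps $S_k$ from subsets of $\mathcal B$ into $L^1((0,T)\times\mathbb T^d)$, each continuous from the $H^{-1}$ norm to $\|\cdot\|_-$. It is stable for $U_0$ if, for all large $k$, $S_kU_0$ is defined and takes its values in a compact subset of $\mathcal A$ independent of $k$.

No uniformity in $k$ is required of the continuity. Any algorithm that depends continuously on finitely many moments $\int U_0\varphi_i$ is a method.

### 2.3. Example 1: the method of Guermond and Popov

Take shape-regular periodic meshes of size $h_k\to0$, with nonnegative first-order Lagrange shape functions $\varphi_i$, and time steps $\Delta t_k\to0$. Let $m_i=\int\varphi_i$ and $c_{ij}=\int\varphi_i\nabla\varphi_j$. Let $d_{ij}=\lambda_{\max}|c_{ij}|$, where $\lambda_{\max}$ is the maximal speed in the Riemann problem between $U_i^n$ and $U_j^n$ in the direction $c_{ij}$. Starting from $U_i^0=m_i^{-1}\int U_0\varphi_i$, the scheme of [15] reads

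$$U_i^{n+1}=U_i^n+\sum_{j\ne i}\theta_{ij}(\bar U_{ij}-U_i^n),\qquad\theta_{ij}=\frac{2\Delta t\,d_{ij}}{m_i},$$

$$\bar U_{ij}=\frac{U_i^n+U_j^n}2-\big(f(U_j^n)-f(U_i^n)\big)\cdot\frac{c_{ij}}{2d_{ij}} .$$

We set $S_kU_0=\sum_iU_i^n\varphi_i$ on $[t^n,t^{n+1})$, provided the CFL condition $\sum_j\theta_{ij}\le\frac12$ holds at every step. This is a method.

It is shown in [15] that $\bar U_{ij}$ is an average of the Riemann solution. Hence $\bar U_{ij}\in\mathcal A$ and, for $\eta=\eta_1,\eta_2$ with flux $Q$,

$$\eta(\bar U_{ij})\le\tfrac12(\eta_i^n+\eta_j^n)-(Q_j^n-Q_i^n)\cdot c_{ij}/(2d_{ij}).\tag{2.1}$$

**Lemma 2.5.** *If this method is stable for $U_0$, every subsequence of $S_kU_0$ has a subsequence converging to an admissible solution.*

*Proof.* Jensen's inequality and (2.1) give

$$m_i\frac{\eta_i^{n+1}-\eta_i^n}{\Delta t}+\sum_jQ_j^n\cdot c_{ij}-\sum_{j\neq i}d_{ij}(\eta_j^n-\eta_i^n)\le0,\tag{2.2}$$

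with equality for the components of $U$.

By continuity the states $\bar U_{ij}$ stay in a compact convex subset of $\mathcal A$, where $\eta_2$ is uniformly convex. Since $U_i^n$ has weight at least $\frac12$ in the update, Jensen's inequality for $\eta_2$ has a remainder at least $c\sum_j\theta_{ij}|\bar U_{ij}-U_i^n|^2$. Summing, and using $\bar U_{ij}=\bar U_{ji}$, we get
$$\sum_n\Delta t\sum_{i,j}d_{ij}|U_i^n-U_j^n|^2\le C.$$

Now test (2.2) with the nodal values of a smooth function. By the Cauchy–Schwarz inequality the viscous term is $O(h_k^{1/2})$. The other terms are consistent, and $U_i^0$ approximates $U_0$ uniformly. Thus every weak limit of the Young measures $\sum_i\varphi_i(x)\delta_{U_i^n}$ satisfies Definition 2.1. ∎

### 2.4. Example 2: artificial viscosity

Let $\epsilon_k\to0$. Let $S_kU_0$ be the classical solution of $\partial_tU+\nabla\cdot f(U)=\epsilon_k\Delta U$, whenever it exists on $[0,T]$ with values in $\mathcal A$.

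To check continuity at $U_0$, replace $f$ by a globally Lipschitz flux that agrees with $f$ near the range of $S_kU_0$ and near the ball $|U-U_*|\le\delta$. Suppose $U_0^j\rightharpoonup U_0$ in $\mathcal B$. The heat semigroup, Duhamel's formula and Gronwall's lemma give uniform convergence of the modified solutions on $[t_0,T]$, for each $t_0>0$. On $[0,t_0]$ they stay within $O(\sqrt{t_0})$ of the ball. So for large $j$ they solve the original equation, and $S_k$ is a method.

Lemma 2.5 also holds for this method, because $\partial_t\eta+\nabla\cdot Q\le\epsilon_k\Delta\eta$.

## 3. Planar flows in a layered gas

In this section we choose the initial density and study the sound waves that it traps.

### 3.1. Lagrangian form

Let $Z(y)>0$ be even. Consider a gas initially at rest, with density $Z^2$ and even pressure $1/\gamma+q_0(y)$ at the point $x_1=\int_0^yZ^{-1}$. Label the particles by $y$, and write
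$$p=1/\gamma+q,\qquad G(q)=1-(1+\gamma q)^{-1/\gamma},\qquad\beta=(1+\gamma q_0)^{1/\gamma}.$$
Smooth planar flows with velocity $(u,0,\dots,0)$ correspond to solutions of

$$\beta\,\partial_tG(q)+Z\partial_yu=0,\qquad Z\partial_tu+\partial_yq=0,\qquad u(t,0)=0,\tag{3.1}$$

on $y\ge0$, extended by reflection. The other unknowns are

$$\rho^{-1}=\beta(1-G(q))Z^{-2},\qquad K=\gamma^{-1/\gamma}\beta Z^{-2},\qquad x_1=\int_0^y Z\rho^{-1}.\tag{3.2}$$

Note that $G'(0)=1$ and $G''(0)=-(\gamma+1)$.

Put $\mu=Z'/(2Z)$. In the variables $(a,b)=(Z^{-1/2}q,Z^{1/2}u)$, the linearization at rest is $\partial_t(a,b)=\mathcal L(a,b)$, where

$$\mathcal L(a,b)=(-b'+\mu b,\ -a'-\mu a).$$

This operator is skew-symmetric under the condition $b(0)=0$. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the Hermitian product and the norm of $L^2(0,\infty)$.

### 3.2. The medium

We choose a small $\kappa\in(0,\frac1{10})$ depending only on $\gamma$, and then a large $\alpha_0$. For $m\ge0$, set

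$$\alpha_m=\alpha_0^{(1+\kappa)^m},\quad R_m=\alpha_m^\kappa,\quad\omega_m=\alpha_m^{50},\quad M_m=R_m^{1/100},\quad\Lambda_m=(\log\alpha_m)^6,$$

$$\tau_m=2^{-m},\qquad L_m=2R_m^{1/4}/\alpha_m,\qquad Y_m=M_m^{-\kappa/80}.$$

We often drop the index $m$. From now on $C$ depends only on $\gamma$. The constants in $\lesssim$ and $O(\cdot)$ may also depend on $\kappa$, but not on $\alpha_0$ or on any index.

For large $\alpha_0$, any fixed power of $\Lambda/\tau$ is smaller than any fixed positive power of $\alpha$. Moreover $L_{m+1}<1/(4\alpha_m)$ and $4L_{m-1}\le2\alpha_m^{-1/2}\le Y_m\le\tau_m/100$.

Fix a smooth bump $\vartheta_0$ supported in $(\frac14,1)$, equal to $1$ on $[\frac12,\frac34]$ and monotone on either side. Let $0\le\zeta_m\le1$ be smooth, supported in $(1/\alpha,L)$, equal to $1$ on $[2/\alpha,L/2]$, with $|\zeta_m'|\lesssim1/y$. With $\ell=8/\kappa$, define the envelopes

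$$P_m(y)=M^{\vartheta_0(\alpha y)},\qquad B_m(y)=\exp\Big(-\ell\int_0^y\frac{\zeta_m(s)}s\,ds\Big).$$

Thus $P_m$ rises from $1$ to $M$ and returns to $1$. The envelope $B_m$ decreases from $1$, like $(\alpha y)^{-\ell}$, to a constant comparable to $\alpha^{-2}$. For an integer $N'$, set

$$\mu=-2\sum_{m\le N'}\Big(\frac{P_m'}{P_m}\cos4\omega_my+\frac{B_m'}{B_m}\cos2\omega_my\Big),\qquad Z=\exp\Big(2\int_0^y\mu\Big).\tag{3.3}$$

A term $-2(F'/F)\cos2\varpi y$ in this sum is called a *grating* with envelope $F$ and carrier $\varpi$. The gratings have disjoint supports. The two of level $m$ contribute at most $5\log\alpha_m$ to $\int|\mu|$. If $L_k\ge Y_m$ then $\alpha_k\le Y_m^{-2}$, so

$$\exp\int_{Y_m}^\infty|\mu|\le M_m^{1/4},\qquad|\mu(y)|\lesssim y^{-1}\log(2+1/y).\tag{3.4}$$

By an integration by parts, level $m$ contributes $O(\alpha_m^2/\omega_m)$ to $\log Z$. Hence $Z$ is uniformly close to $1$, converges uniformly as $N'\to\infty$, and equals $1+O(\alpha_m^{-10})$ on $[0,2\alpha_m^{-1/2}]$. All estimates below are uniform in $N'$.

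Let $\mathcal T_\nu(y,y')$ be the propagator of the ordinary differential equation $\mathcal Lw=i\nu w$. For $\mu=0$ it is unitary and transports the orthonormal vectors
$$v_1=(\cos\nu y,-i\sin\nu y),\qquad v_2=(-i\sin\nu y,\cos\nu y).$$

**Lemma 3.1.** *(i) On an interval where $\mu=2g\cos2\varpi y$, let $V=\sup|g|+TV(g)$ and $I=2\int|g|$. Then $|\mathcal T_\nu|\le e^I$. If $\epsilon=V(1+I)/\big||\nu|-\varpi\big|$ is small enough, $\mathcal T_\nu$ differs from the free propagator by $O(\epsilon)$.*

*(ii) Let $\nu=j\omega_m+j'\omega_{m-1}>0$ with integers $|j|,|j'|\lesssim1$. Let $F$ be the envelope of the grating with carrier $\nu$, or $F=1$ if there is none. Up to an error $O(\alpha_m^{-10})$, for all $y,y'\ge0$,*

$$\mathcal T_\nu(y,y')v_1(y')=\frac{F(y)}{F(y')}v_1(y),\qquad\mathcal T_\nu(y,y')v_2(y')=\frac{F(y')}{F(y)}v_2(y).$$

*Proof.* In the variables $e^{\pm i\nu y}(a\pm b)$ the propagator satisfies $\tilde{\mathcal T}'=Q\tilde{\mathcal T}$, where $Q$ has zero diagonal and off-diagonal entries $-\mu e^{\pm2i\nu y}$. Gronwall's lemma gives the first bound. The primitive $Q^\sharp$ of $Q$ is $O(V/||\nu|-\varpi|)$, and
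$$\tilde{\mathcal T}=\mathrm{Id}+Q^\sharp\tilde{\mathcal T}-\int Q^\sharp Q\tilde{\mathcal T}.$$
This proves (i).

In (ii), every carrier other than $\nu$ is at distance at least $\omega_{m-1}/2$ from $\nu$, and at least $\omega_k/2$ if its level $k$ exceeds $m$. By (i), these gratings together cause an error $O(\alpha_m^{-20})$.

On the grating with carrier $\nu$, the nonoscillating part of $Q$ has off-diagonal entries $F'/F$ and generates the stated propagator, whose norm is $O(\alpha_m^2)$. The rest of $Q$ has a primitive $O(V/\nu)$. One integration by parts in Duhamel's formula bounds its effect by $O(V(1+I)e^I/\nu)=O(\alpha_m^6/\omega_{m-1})$. ∎

Negative frequencies are obtained by conjugation.

### 3.3. Trapped modes

Multiply $\mathcal T_{\omega_m}(y,0)(1,0)$ by a smooth cutoff equal to $1$ on $[0,L_m]$ and to $0$ beyond $2L_m$, and normalize the result in $L^2$. Call it $\Phi_m$. Its first component $\phi_m$ is real, and its second component is imaginary and vanishes at $0$. By Lemma 3.1,

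$$\Phi_m=c_m\big(B_mv_1+O(\alpha^{-2})\big),\qquad\tfrac14\alpha\le c_m^2\le4\alpha,\qquad\|(\mathcal L-i\omega_m)\Phi_m\|\lesssim\alpha^{-1}.\tag{3.5}$$

The next lemma says that this mode is the only wave that remains concentrated at the scale $1/\alpha_m$.

**Lemma 3.2.** *Let $w\in L^2(0,\infty)$ satisfy $(\mathcal L-i\nu)w=f$ on $(0,2Y)$, where $1/\alpha\le Y\le1$. Put $\mathcal D=Y^{-1/2}\|w\|+Y^{1/2}\|f\|_{L^2(0,2Y)}$.*

*(i) If $|\nu|$ is as in Lemma 3.1(ii) and is not a carrier, then $|w|\lesssim\mathcal D$ on $(0,Y)$.*

*(ii) If $\nu=\omega_m$, then $|w-\langle w,\Phi_m\rangle\Phi_m|\lesssim\mathcal D$ on $(0,Y)$.*

*(iii) If $Y=\alpha^{-1/2}$, then for every real $\nu$,*

$$\int_{L_{m+1}}^\infty\frac{|w|^2}{1+\alpha y}\,dy\lesssim|\langle w,\Phi_m\rangle|^2+|\langle\bar w,\Phi_m\rangle|^2+\frac{\|w\|^2}\Lambda+\frac1\alpha\|f\|_{L^2(0,2Y)}^2 .$$

*Proof.* Choose $y_1\in(Y,2Y)$ with $|w(y_1)|\le Y^{-1/2}\|w\|$. Variation of constants from $y_1$ proves (i).

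In case (ii) it gives $|w|\lesssim\alpha^2\mathcal D$ on $(0,2Y)$, so the errors in Lemma 3.1 contribute $O(\mathcal D)$. Integrate the $v_2$-component backward from $y_1$ and the $v_1$-component forward from $0$. Since $B_m$ is nonincreasing, both propagation factors are at most $1$. Thus $w=c'B_mv_1+O(\mathcal D)$ on $(0,Y)$, and $|c'|\lesssim\alpha^{1/2}\|w\|+\mathcal D$. By (3.5), $w=c\Phi_m+O(\mathcal D)$ there.

We have $\|\Phi_m\|_{L^1}\lesssim\alpha^{-1/2}$ and $\|\Phi_m\|_{L^2(Y,\infty)}\lesssim(\alpha Y)^{-1/2}$. Hence $c=\langle w,\Phi_m\rangle+O(\alpha^{-1/2}\mathcal D)$, which proves (ii).

In (iii), the region $y\ge\Lambda/\alpha$ contributes at most $\|w\|^2/\Lambda$. On the rest, the weight has integral $O(\alpha^{-1}\log\Lambda)$. There are two cases.

If $||\nu|-\omega|\le\alpha/\Lambda^2$, apply (ii) to $w$ or $\bar w$ with $Y=\Lambda^2/\alpha$, placing the detuning in $f$.

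Otherwise put $D=R^{1/2}/\alpha$. Only the gratings of level $m$ meet $[L_{m+1},2D]$. By Lemma 3.1(i), the propagator is at most $M^4$ across the first one. Across the second it is at most $\Lambda^{6\ell}$ up to $y=\Lambda^3/\alpha$, and $O(1)$ beyond. The argument for (i), with $Y=D$, gives
$$|w|\lesssim R^{1/20}\big(D^{-1/2}\|w\|+D^{1/2}\|f\|_{L^2(0,2D)}\big)$$
on $[L_{m+1},D]$, which is enough. ∎

## 4. The background flow

Fix $N$ with $2\le N<N'$. We construct a flow in which two sound pulses reach $y=0$ during each interval $J_m=[\tau_m/2,\tau_m]$, $1\le m<N$, and during $J_N=[0,\tau_N]$. The first pulse amplifies the mode $\Phi_m$. The second transfers a small part of it to $\Phi_{m-1}$.

### 4.1. The pulses

The intended amplitudes of $\Phi_m$ after and before amplification are

$$A_m^+=\omega_m^{-4}/\Lambda_m,\qquad A_m^-=R_{m+1}^{-100}A_{m+1}^+ .$$

Then $R^{300}\le A_m^+/A_m^-\le R^{400}$. Each pulse has the leading term

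$$q^0=\frac\varepsilon\varpi\chi(t)F(y)\cos(\varpi y)\sin(\varpi t),\tag{4.1}$$

where $0\le\chi\le1$ is a fixed nonzero smooth bump in the variable $t/\tau$.

For the *amplifier*, $\varpi=2\omega_m$, $F=P_m$ and $\operatorname{supp}\chi\subset[0.6\tau,0.7\tau]$. We choose $\varepsilon$ so that

$$\Gamma\int\chi=\log\frac{A_m^+}{A_m^-},\qquad\Gamma:=\frac{(\gamma+1)\varepsilon}4\int P_m\cos(\varpi y)\,\phi_m^2\,dy .$$

For the *converter*, $\varpi=\omega_m-\omega_{m-1}$, $F=1$ and $\operatorname{supp}\chi\subset[0.8\tau,0.9\tau]$. We choose $\varepsilon$ so that

$$\Gamma'\int\chi=R^{-100},\qquad\Gamma':=-\frac{(\gamma+1)\varepsilon\,\omega_{m-1}}{2\varpi}\int\cos(\varpi y)\,\phi_m\phi_{m-1}\,dy .$$

Insert (3.5) in the two integrals over $y$. In each, the product of three cosines has mean $\frac14$, and the oscillating terms are small by an integration by parts. The first integral is therefore at least $M/100$, and the second is at least $R^{-1}$. Consequently

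$$\Omega_m:=\varepsilon M\le C\tau^{-1}\log R\quad\text{(amplifier)},\qquad|\varepsilon|\le R^{-47}\quad\text{(converter)}.\tag{4.2}$$

In both cases $|\varepsilon|\le M^{-1/2}$.

**Lemma 4.1.** *For each pulse there is a smooth $V=(q,u)$ on $\mathbb R\times[0,Y_m]$, supported in time in $\operatorname{supp}\chi$, with $u(t,0)=0$, that solves (3.1) with $\beta=1$ up to a residual $r$. Moreover*

$$|\partial_t^jr|\lesssim\omega^{j-5}\quad(j\le3),\qquad|\partial_t^jV|\le C|\varepsilon|F\omega^{j-1}\quad(j\le4),$$

*and $|q-q^0|\lesssim\alpha^{-1/3}\omega^{-1}$ for $y\le2\alpha^{-1/2}$.*

*Proof.* We seek $V=\varpi^{-1}\mathbf V(t,y,\varpi t)$, where $\mathbf V=(\mathbf q,\mathbf u)$ is a trigonometric polynomial in its third variable $\theta$. Replace $G$ by its Taylor polynomial $q+\sum_{i=2}^6G_iq^i$. The equations become

$$\partial_y\mathbf V+\varpi\partial_\theta(Z\mathbf u,Z^{-1}\mathbf q)=\mathcal N(\mathbf V),$$

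$$\mathcal N(\mathbf V)=-\partial_t(Z\mathbf u,Z^{-1}\mathbf q)-\Big(0,\ Z^{-1}(\partial_\theta+\varpi^{-1}\partial_t)\sum_{i=2}^6G_i\varpi^{2-i}\mathbf q^i\Big).$$

On the harmonic $e^{ij\theta}$, the propagator of the left side is $\mathcal T_{j\varpi}$, up to the factors $Z^{\pm1/2}$. For $j=0$ it is the identity. By Lemma 3.1, for $y\ge y'$ it is $O(M^4)$, and it is $O(1)$ if $y'\ge1/\alpha$.

Let $\mathbf V^0$ solve the homogeneous equation with value $(\varepsilon\chi\sin\theta,0)$ at $y=0$. Let $\mathbf V^{n+1}$ have the same value at $y=0$ and right side $\mathcal N(\mathbf V^n)$. By Lemma 3.1, $\mathbf V^0$ yields (4.1) up to $O(\alpha^{-5}\omega^{-1})$ for $y\le2\alpha^{-1/2}$.

Let $|\cdot|_s$ be the sum of $\tau^i\sup_t|\partial_t^i\cdot|$ over the harmonics and over $i\le s$. Then $|\mathbf V^0|_s\lesssim|\varepsilon|F$ and, for arguments smaller than $\varpi$,

$$|\mathcal N(\mathbf V)-\mathcal N(\mathbf V')|_s\lesssim\big(\tau^{-1}+|\mathbf V|_{s+1}+|\mathbf V'|_{s+1}\big)|\mathbf V-\mathbf V'|_{s+1}.$$

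By (4.2) and induction, for each fixed $n\ge1$ and $s$,

$$|\mathbf V^n-\mathbf V^{n-1}|_s(y)\lesssim|\varepsilon|\big(\tau^{-1}(y+R/\alpha)\big)^n .$$

For $y\le Y_m$ the quantity in parentheses is at most $\alpha^{-c}$, where $c=c(\kappa)>0$. After a number of iterations depending only on $\kappa$, the residual is as small as claimed. The Taylor remainder contributes $O(\Omega^7\omega^{j-6})$ to $\partial_t^jr$. The iteration preserves the support in $t$. ∎

### 4.2. Extension away from the origin

The *core* of level $m$ is the set where $t$ lies in the support of the amplifier and $1/(4\alpha)\le y\le1/\alpha$. For $t\ge0$, let $\Theta=1+\Omega_m$ on this core, and $\Theta=1$ outside all the cores.

**Lemma 4.2.** *There is a pair $\bar V=(\bar q,\bar u)$ on $\mathbb R\times[0,6]$, continuous with all its time derivatives and piecewise smooth in $y$, with the following properties. Put $\bar\beta=(1+\gamma\bar q(0,\cdot))^{1/\gamma}$.*

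*(i) For $t\ge0$, $\bar V$ solves (3.1) with coefficient $\bar\beta$, up to a residual $r$ supported in the supports of the pulses and bounded as in Lemma 4.1. It is uniformly small.*

*(ii) $\bar u(0,\cdot)=0$, and $\bar q(0,\cdot)$ is smooth and small in $C^1$. Also, $\bar V$ vanishes near $\{0\}\times[0,\tau_N/4]$.*

*(iii) On $J_m\times[0,Y_m]$, $\bar V$ is the sum of the two pulses of level $m$, and $|\bar\beta-1|\le\omega_m^{-10}$.*

*(iv) Let $\bar c=(\bar\beta G'(\bar q))^{-1/2}$, and let $\sigma$ solve $\partial_t\sigma+\bar c\,\partial_y\sigma=0$, $\sigma(t,0)=t$. Then $\frac12\le\partial_t\sigma\le2$ and $t-2y\le\sigma\le t$. For $t\ge0$ and $1\le j\le4$,*

$$|\partial_t^j\bar V|\le C\Theta\,\omega_m^{j-1}\qquad\text{where }\sigma\ge\tau_m/2 .$$

*For $m=N$ this bound holds without restriction on $\sigma$.*

Here "small" means tending to zero as $\alpha_0\to\infty$, uniformly in $N$ and $N'$.

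*Proof.* Add to each pulse its reflection in time, with $q$ even and $u$ odd. Let $V_m$ be the resulting sum at level $m$. We set
$$\bar V=W+\sum_mV_m1_{\{y<Y_m\}},$$
where $W$ is obtained by solving (3.1) exactly with $y$ as the evolution variable. It vanishes for $y<Y_N$, and at $y=Y_m$ we add $V_m(\cdot,Y_m)$ to its value. The coefficient is determined during the evolution by
$$\bar\beta'=-\bar\beta^{1-\gamma}Z\,\partial_t\bar u(0,y),\qquad\bar\beta(0)=1,$$
which is equivalent to the stated formula for $\bar\beta$.

For $W=(q,u)$, put $\tilde Z=Z\bar\beta^{-1/2}$ and $w_\pm=\tilde Z^{-1/2}\int_0^q\sqrt{G'}\pm\tilde Z^{1/2}u$. Then

$$\partial_yw_\pm\pm c^{-1}\partial_tw_\pm=-\Big(\mu-\frac{\bar\beta'}{4\bar\beta}\Big)w_\mp,\qquad c=(\bar\beta G'(q))^{-1/2}.\tag{4.3}$$

This diagonal system, coupled to the equation for $\bar\beta$, is solved locally by iteration along characteristics. The solution continues as long as it is small in $C^1$.

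Consider the solution generated by some of the pulses, of levels at most $m$, and let
$$\mathcal G(y)=\sum_{j=0}^4\omega_m^{-(j-1)_+}\max_\pm\sup_t|\partial_t^jw_\pm|.$$
Differentiating (4.3) in $t$ gives $\mathcal G'\le|\mu|\mathcal G+C(\mathcal G+|\bar\beta'|)\mathcal G$. Each level $k$ adds at most $CM_k^{-1/2}$ to $\mathcal G$, at $y=Y_k$. For the full solution, $|\bar\beta'|\le C\mathcal G$. By (3.4) and a continuity argument, applied first to the full solution,

$$\mathcal G\le C\sum_kM_k^{-1/4}\qquad\text{on }[0,6],\tag{4.4}$$

where the sum runs over the levels that are present. Thus $W$ exists, and by uniqueness it has the symmetry of the pulses.

The characteristics satisfy $|dt/dy|\le2$. Hence, for $y<Y_m$, $W$ is supported in $|t|<\tau_m/2$, and the supports in the sum defining $\bar V$ are disjoint. Level $k$ reaches $t=0$ only for $y>\tau_k/4$. This gives (ii) and the first part of (iii).

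For $y\le Y_m$, the levels that reach $t=0$ satisfy $\tau_k\le4Y_m$. So $k-m$ exceeds any prescribed constant when $\alpha_0$ is large. Applying (4.4) to these levels gives the bound on $\bar\beta-1$, and then (i).

The integral $\int_0^6\sup_t|\partial_t\bar q|\,dy$ is small by (4.4) and Lemma 4.1. This gives the bounds on $\sigma$. Finally, the curve $\sigma=\tau_m/2$ is a characteristic, and the pulses of levels $k>m$ lie below it. They do not affect $W$ above it. So (iv) follows from (4.4) and Lemma 4.1. ∎

## 5. Stability analysis

For $\lambda\in\{0,1\}$, let $(q,u)$ be the solution of (3.1) with initial values

$$u=0,\qquad q_0=\bar q(0,\cdot)+2\lambda A_N^-Z^{1/2}\phi_N,\tag{5.1}$$

where $q_0$ is cut off smoothly between $y=5$ and $y=6$. These data are smooth after reflection. The solution is smooth as long as it stays small and bounded in $C^1$.

In the region $y\ge4$ the solution is determined by data that are small in $C^1$, in a zone where $Z$ is constant. By the method of characteristics it stays small in $C^1$ there up to $t=\frac12$.

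For $y\le4$, set
$$z=(a,b)=\big(Z^{-1/2}(q-\bar q),\ Z^{1/2}(u-\bar u)\big).$$
This vanishes for $2\le y\le4$, and we extend it by zero. We write $z_j=(a_j,b_j)=\partial_t^jz$ and

$$s_k(t)=e^{-i\omega_kt}\langle z(t),\Phi_k\rangle .$$

Subtracting the equations gives

$$\partial_t\big(z+(n,0)\big)=\mathcal Lz-Z^{-1/2}r,\qquad n=Z^{-1/2}\big(\beta G(q)-\bar\beta G(\bar q)-q+\bar q\big).\tag{5.2}$$

The difference $\beta-\bar\beta$ is supported in $[0,2L_N]$. It satisfies $\|\beta-\bar\beta\|\lesssim A_N^-$ and $|\beta-\bar\beta|\le\omega_N^{-3}$, and $|\beta'|\le1$.

### 5.1. A weighted energy

Let $\hat\omega$ be a smooth nonincreasing function equal to $\omega_m$ on $[0.55\tau_m,\tau_m]$, $1\le m\le N$, and to $\omega_{N+1}$ on $(-\infty,\tau_N/2]$. We require $|(\log\hat\omega)'|\lesssim\tau_m^{-1}\log\alpha_m$ on $J_m$. With $\hat\omega=\hat\omega(\sigma(t,y))$ and $g=\beta G'(q)$, define

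$$e_j=\tfrac12(ga_j^2+b_j^2),\qquad\mathcal E(t)=\sum_{j=0}^3\int\hat\omega^{8-2j}e_j\,dy .$$

Since $\sigma\le t$, we have

$$\|z_j(t)\|\lesssim\omega_m^{j-4}\mathcal E(t)^{1/2}\qquad(t\le\tau_m).\tag{5.3}$$

In §§5.1–5.3 we assume that the solution exists up to the left endpoint $t_0$ of $J_m$, with

$$\mathcal E(t_0)\le1,\qquad|s_m(t_0)|\le2A_m^- .\tag{5.4}$$

**Lemma 5.1.** *The solution exists on $J_m$, where $|z_j|\le\hat\omega^{j-5/2}$ for $j\le2$. The number $\mathcal E^*=\sup_{J_m}\mathcal E$ satisfies $\mathcal E^*\le R^C$ and*

$$\mathcal E^*\le e^{C\tau}\Big(\mathcal E(t_0)+R^{-1}+C\Omega\iint_{\rm core}\sum_j\omega^{8-2j}e_j\Big).\tag{5.5}$$

*Proof.* Assume provisionally the pointwise bounds on $z_j$. Differentiating the equations in $t$ gives

$$g\,\partial_ta_j+\partial_yb_j-\mu b_j=f_j,\qquad\partial_tb_j+\partial_ya_j+\mu a_j=f_j',\tag{5.6}$$

and, by Lemma 4.2(iv) and the chain rule,

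$$|f_j|+|f_j'|\le C\Theta\sum_{i\le j}\hat\omega^{j-i}|z_i|+r_j .\tag{5.7}$$

Here $r_j=C|\partial_t^jr|+C|(\beta-\bar\beta)\partial_t^{j+1}G(\bar q)|$, and $\|\hat\omega^{4-j}r_j\|\le R^{-1}$.

The terms containing $\mu$ cancel in the energy identity:
$$\partial_te_j+\partial_y(a_jb_j)=\tfrac12a_j^2\partial_tg+a_jf_j+b_jf_j'.$$
Differentiating the weight produces the term $(\hat\omega^{8-2j})'\,\partial_t\sigma\,(e_j-a_jb_j/\bar c)$. Since $|a_jb_j|\le g^{-1/2}e_j$,
$$e_j-a_jb_j/\bar c\ge-C(|z|+|\beta-\bar\beta|)e_j.$$
The weight is nonincreasing, so this term is at most $\hat\omega^{8-2j}e_j$. The flux vanishes at $y=0$. We obtain

$$\mathcal E'\le C\int\Theta\sum_j\hat\omega^{8-2j}e_j\,dy+CR^{-2}.$$

This gives (5.5), and also $\mathcal E^*\le R^C$, because $\Omega\tau\le C\log R$.

The $y$-derivatives of $\partial_t^j(q-\bar q,u-\bar u)$ are given by (5.6) in terms of $z_{j+1},f_j,f_j'$, with no factor $\mu$. The one-dimensional Sobolev inequality therefore gives $\hat\omega^{3-j}|z_j|\lesssim1+\mathcal E^{1/2}$ for $j\le2$. Since $R^C\ll\omega^{1/2}$ for small $\kappa$, this improves the provisional bounds. The solution thus continues throughout $J_m$. ∎

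We call a quantity *negligible* if it is $O(R^C\alpha^{-1/4})$. Only finitely many exponents $C$ occur, and they do not depend on $\kappa$. We fix $\kappa$ so small that all negligible quantities below are at most $R^{-1000}$.

### 5.2. The amplitudes of the modes

**Lemma 5.2.** *Up to errors that are $\omega^{-4}$ times a negligible quantity, the following statements hold on $J_m$.*

*(i) Before the converter, $s_{m-1}$ is constant, and with the amplifier's $\chi$ and $X(t)=\Gamma\int_{t_0}^t\chi$,*

$$s_m(t)=e^{X(t)}\operatorname{Re}s_m(t_0)+ie^{-X(t)}\operatorname{Im}s_m(t_0).$$

*(ii) Afterward, $s_m$ changes by $O(R^{-47}\omega^{-4}\sqrt{\mathcal E^*})$, and $s_{m-1}$ changes by $\Gamma'\int\chi s_m\,dt$, with the converter's $\chi$.*

*Proof.* Put $Y=\alpha^{-1/2}$, so that $\Phi_m$ and $\Phi_{m-1}$ are supported in $[0,Y]$. In this proof "small" means $\omega^{-4}$ times a negligible quantity. On $[0,2Y]$, Lemmas 4.1, 4.2(iii) and 5.1 give

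$$n=-(\gamma+1)q^0a+(\beta-\bar\beta)q^0+n_1,\qquad\omega\|n_1\|\ \text{small},\qquad\|\partial_tn\|\lesssim R^C\omega^{-4}.\tag{5.8}$$

For $k\in\{m,m-1\}$, the quantity $\tilde s_k=e^{-i\omega_kt}\langle z+(n,0),\Phi_k\rangle$ differs from $s_k$ by a small error. By (5.2) and (3.5), $\tilde s_k'=-i\omega_ke^{-i\omega_kt}\int n\phi_k\,dy$ up to a small error.

Multiply this equation by a real function $h(t)$ with $\sup|h|+\int|h'|\le R^C$, and integrate over any subinterval of $J_m$. The term $(\beta-\bar\beta)q^0$ oscillates with the frequencies $\omega_k\pm\varpi$, which have modulus at least $\omega_{m-1}$. Its contribution is small after an integration by parts. Thus, up to a small error,

$$\int h\,\tilde s_k'\,dt=\frac{(\gamma+1)\varepsilon\omega_k}{2\varpi}\int F\cos(\varpi y)\,\phi_k\,\big(w_{\omega_k-\varpi}-w_{\omega_k+\varpi}\big)_1\,dy,\tag{5.9}$$

where $w_\nu=\int h\chi e^{-i\nu t}z\,dt$ and the index $1$ denotes the first component.

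Integrate (5.2) by parts in time, keeping the boundary terms. By (5.8), both $\|w_\nu\|$ and $\|(\mathcal L-i\nu)w_\nu\|_{L^2(0,2Y)}$ are $O(R^C\omega^{-4})$. So Lemma 3.2 applies with $\mathcal D\lesssim R^C\alpha^{1/4}\omega^{-4}$. Since $\|F\phi_k\|_{L^1}\lesssim R\alpha^{-1/2}$, errors of size $\mathcal D$ contribute a small amount to (5.9).

For the amplifier and $k=m$, the two frequencies are $-\omega_m$ and $3\omega_m$. The second is not a carrier. For the first, Lemma 3.2(ii) applied to $\bar w_\nu$ gives $(w_\nu)_1=\phi_m\int h\chi\bar s_m+O(\mathcal D)$. Hence (5.9) equals $\Gamma\int h\chi\bar s_m$ up to a small error. Take real parts with $h=e^{-X}$ and imaginary parts with $h=e^X$. This gives the formula in (i).

For the amplifier and $k=m-1$, neither $|\omega_{m-1}-2\omega_m|$ nor $\omega_{m-1}+2\omega_m$ is a carrier. So $s_{m-1}$ is constant up to a small error.

For the converter, take $h=1$. If $k=m-1$, the frequencies are $2\omega_{m-1}-\omega_m$ and $\omega_m$. Only the second contributes, and it gives $\Gamma'\int\chi s_m$. If $k=m$, bound (5.9) directly with (4.2) and (5.3). ∎

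### 5.3. The energy in the core

The bound $R^C$ in Lemma 5.1 cannot be iterated. We now show that the amplifier adds almost nothing to $\mathcal E$.

**Lemma 5.3.** *We have $\mathcal E^*\le e^{C\tau}\big(\mathcal E(t_0)+O((1+\mathcal E^*)/\log\alpha)\big)$.*

*Proof.* Let $\tilde\chi$ be a fixed bump in $t/\tau$, equal to $1$ on $[0.6\tau,0.7\tau]$ and supported in $[0.57\tau,0.75\tau]$. Put

$$F_j^2=\omega^{8-2j}\iint_{y\ge L_{m+1}}\frac{\tilde\chi^2|z_j|^2}{1+\alpha y}\,dy\,dt .$$

By (5.4) and Lemma 5.2(i), $|s_m|\le3A_m^+$ on the support of $\tilde\chi$.

*Orders $j\le2$.* On $[0,2\alpha^{-1/2}]$ we have $|g-1|\lesssim R/\omega$. So (5.6), (5.7) and (5.3) show that $(\partial_t-\mathcal L)(\tilde\chi z_j)$ and $\tilde\chi(\partial_t-\mathcal L)z_j$ have norm $O(R^C\omega^{j-4})$ there. With (3.5), this also gives
$$|\langle z_j,\Phi_m\rangle|\lesssim\omega^jA_m^+$$
on the support of $\tilde\chi$. Take the Fourier transform in $t$, apply Lemma 3.2(iii) at each frequency, and use Plancherel's theorem. We get

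$$F_j^2\lesssim\tau(1+\mathcal E^*)/\Lambda\qquad(j\le2).\tag{5.10}$$

*Order $3$.* Equations (5.6) imply the two identities

$$\partial_t(ga_3b_3)+\partial_ye_3+\mu(ga_3^2-b_3^2)=O\big(\Theta|z_3|^2+|z_3|(|f_3|+|f_3'|)\big),$$

$$ga_3^2-b_3^2=-\partial_y(a_3b_2)-\partial_t(b_2b_3)+a_3f_2+b_2f_3'.$$

Let $D=R^{1/2}/\alpha$. Let $h(y)$ vanish for $y\le L_{m+1}$, satisfy $h'=(1+\alpha y)^{-1}$ on $[L_{m+1},D]$, decrease linearly to $0$ on $[D,2D]$, and vanish beyond. Only the gratings of level $m$ meet its support, and

$$h\lesssim\frac{\log\alpha}\alpha,\qquad|h\mu|\lesssim\log^2\alpha,\qquad|(h\mu)'|\lesssim\frac{\omega\log^2\alpha}{1+\alpha y}.$$

Also $|h'|\lesssim R^{-1/3}$ on $[D,2D]$.

Multiply the first identity by $\omega^2\tilde\chi^2h$, insert the second, and integrate by parts. The term $\partial_ye_3$ controls $F_3^2$, up to $O(\tau R^{-1/3}\mathcal E^*)$ coming from $y\ge D$. The term $(h\mu)'a_3b_2$ contributes $O(F_2F_3\log^2\alpha)$. Each remaining term either contains the factor $h$ without $\mu$, or is smaller than the leading order by a factor $\omega$. These terms are $\tau$ times a negligible quantity. Hence, by (5.10),

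$$F_3^2\lesssim\tau\log^4\alpha\,(1+\mathcal E^*)/\Lambda .$$

The integral in (5.5) is $O(\sum_jF_j^2)$. Since $\Omega\tau\lesssim\log\alpha$ and $\Lambda=\log^6\alpha$, the lemma follows. ∎

### 5.4. The chain of amplifiers

**Proposition 5.4.** *For large $\alpha_0$, the solution with data (5.1) exists on $[0,\frac12]$ and satisfies $\mathcal E\le1$. For $1\le m\le N$,*

$$|s_{m-1}(\tau_m)-\lambda A_{m-1}^-|\le\tfrac14A_{m-1}^- .$$

*Proof.* At $t=0$, $z$ is supported in $[0,2L_N]$, where the background vanishes. There $\partial_tq$, $\partial_t^2u$ and $\partial_t^3q$ vanish, and
$$\partial_tu=-q_0'/Z,\qquad\partial_t^2q=Z(q_0'/Z)'/g,\qquad\partial_t^3u=-(\partial_t^2q)'/Z.$$
The equation for $\Phi_N$ gives $\|z_j(0)\|\lesssim R_N\omega_N^jA_N^-$. So $\mathcal E(0)\le R_N^{-1}$. By (3.5), $\int\phi_N^2=\frac12+O(\alpha_N^{-1})$, and therefore $|s_N(0)-\lambda A_N^-|\le R_N^{-1}A_N^-$.

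We argue by descending induction on $m$. Suppose that (5.4) holds, with $|s_m(t_0)-\lambda A_m^-|\le\delta_mA_m^-$ and $\delta_m\le\frac14$.

Lemma 5.3 controls $\mathcal E$ on $J_m$. The series $\sum\tau_m$ converges, and $\sum1/\log\alpha_m$ is as small as we wish. So iterating that lemma keeps $\mathcal E\le1$.

By (5.3) at the preceding level, $|s_{m-1}(t_0)|\lesssim\omega_{m+1}^{-4}=R^{-200}\omega^{-4}$. This is much smaller than $A_{m-1}^-=R^{-100}A_m^+$. By Lemma 5.2, throughout the converter,
$$|s_m-\lambda A_m^+|\le(\delta_m+R^{-2})A_m^+.$$
Since $\Gamma'\chi\ge0$ has integral $R^{-100}$, we conclude that

$$|s_{m-1}(\tau_m)-\lambda A_{m-1}^-|\le(\delta_m+R^{-1})A_{m-1}^- .$$

The sum of the $R_m^{-1}$ is small, which closes the induction. ∎

## 6. Divergence

### 6.1. Sensitivity to the initial pressure

**Proposition 6.1.** *There are regular solutions $(\rho_n,u_n,p_n)$ on $[0,\frac12]\times\mathbb T$, with no transverse velocity and as close as we wish to $U_*$, such that:*

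*(i) they all have the same initial density $\rho_0$ and zero initial velocity;*

*(ii) the initial pressures $p_n(0)$ converge uniformly;*

*(iii) the even and the odd subsequences converge uniformly, to limits that differ on $[0,\frac14]\times\mathbb T$.*

*Proof.* The solutions of Proposition 5.4 satisfy $|\partial_{t,y}(q,u)|\lesssim\Theta$, and $\int_0^7\Theta^2dy\lesssim1$. They are therefore equicontinuous, uniformly in $N$ and $N'$. They are constant for $y\ge7$, so (3.2) and reflection give periodic solutions of (1.1).

Fix $N$ and let $N'\to\infty$ along a subsequence. By Lemmas 4.2 and 5.1, the first two time derivatives of $(q,u)$ are bounded on $y\le4$, with a bound that depends on $N$ but not on $N'$. Since $u(t,0)=0$, equation (3.1) gives $|u|+|\partial_tu|+|\partial_yq|\le C_Ny$. By (3.2) and (3.4), the limit $U^{N,\lambda}$ is regular. Its initial density is $Z^2$ at the point $\int_0^yZ^{-1}$, where $Z$ now contains all the gratings. This does not depend on $N$ or $\lambda$.

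Choose a subsequence of $N$ along which $U^{N,0}$ and $U^{N,1}$ both converge uniformly. By (5.1), the difference of their initial pressures tends to zero. The background is the same for both values of $\lambda$. So Proposition 5.4 with $m=2$ shows that the two pairs $(q,u)$ differ at $t=\frac14$ by at least $A_1^-/4$ in $L^2$. The limits thus differ in Lagrangian variables, and hence in Eulerian variables. Finally, alternate between $\lambda=0$ and $\lambda=1$. ∎

### 6.2. The main results

**Theorem 6.2.** *Let $d\ge2$, $\gamma>1$, and let $(S_k)$ be a method such that, for each $U_0\in\mathcal B$, $S_kU_0$ is defined for large $k$. Suppose that $S_kU_0$ converges to the regular solution whenever $U_0\in\mathcal B$ has one. Then there is $U_0\in\mathcal B$ for which $S_kU_0$ has two different limit points. Both are continuous solutions of (1.1) with datum $U_0$ that conserve the entropies $\eta_1,\eta_2$.*

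*Consequently, no method converges to an admissible solution for every $U_0\in\mathcal B$.*

*Proof.* We first make the pressures in Proposition 6.1 decrease. Let $p_\infty$ be their limit and let $\epsilon>0$ be small. Passing to a subsequence that preserves parity, assume $|p_n(0)/p_\infty-1|\le\epsilon16^{-n}$. Replace the $n$th solution by
$$(\rho_n,\ l_nu_n,\ l_n^2p_n)(l_nt,x_1),\qquad l_n^2=1+4\epsilon16^{-n}.$$
This is again a regular solution on $[0,T]$, with the same initial density and velocity. The two limits are unchanged. With the same notation for the new solutions, we now have $0<p_n(0)-p_{n+1}(0)\le C\epsilon16^{-n}$. Put

$$g_n=\Big(\frac{4\,(p_n(0)-p_{n+1}(0))}{(\gamma-1)\rho_0}\Big)^{1/2},\qquad\|g_n\|_\infty\le C\sqrt\epsilon\,4^{-n}.$$

Let $v_n(x_1)$ be smooth, and let $U_0^n$ be the datum with density $\rho_0$, velocity $(0,v_n,0,\dots,0)$ and pressure $p_n(0)$. The transverse velocity is transported by $u_n$ and does not affect the other unknowns. So $U_0^n$ has a regular solution $U^n$.

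We choose $v_n$ inductively, starting from $v_1=0$. Given $v_n$, choose $k_n>k_{n-1}$ with $\|S_{k_n}U_0^n-U^n\|_-\le1/n$. By continuity of $S_{k_n}$, there is $\epsilon_n>0$ such that, for every $U_0$ in its domain,

$$\|U_0-U_0^n\|_{H^{-1}}\le\epsilon_n\quad\Longrightarrow\quad\|S_{k_n}U_0-U^n\|_-\le2/n.\tag{6.1}$$

We may assume $\epsilon_n\le\epsilon_{n-1}/2$.

Consider $v_{n+1}=v_n+g_n\sin(\pi jx_1/10)$. As the integer $j$ tends to infinity, the change of momentum tends weakly to zero. The change of total energy tends weakly to

$$\frac{p_{n+1}(0)-p_n(0)}{\gamma-1}+\frac14\rho_0g_n^2=0 .$$

Fix a large $j$, and then replace $g_n$ by a sufficiently close smooth function. This gives a smooth $v_{n+1}$ with

$$\|U_0^{n+1}-U_0^n\|_{H^{-1}}\le\epsilon_n/2,\qquad\|v_{n+1}-v_n\|_\infty\le C\sqrt\epsilon\,4^{-n}.$$

If $\epsilon$ and $1/\alpha_0$ are small, all these data lie in $\mathcal B$. They converge uniformly to some $U_0\in\mathcal B$, and $\|U_0-U_0^n\|_{H^{-1}}\le\epsilon_n$ for every $n$. By (6.1), $\|S_{k_n}U_0-U^n\|_-\to0$.

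The functions $v_n$ converge uniformly, and the particle paths converge uniformly along each parity. Hence $U^{2n}$ and $U^{2n+1}$ converge uniformly, to two different continuous solutions with datum $U_0$. Each $U^n$ conserves the entropies, so the limits do too.

For the last assertion, suppose that a method converged to an admissible solution for all data in $\mathcal B$. By Lemma 2.3 it would satisfy the hypotheses above, and so it would diverge for some datum. ∎

**Theorem 6.3.** *Let $d\ge2$ and $\gamma>1$. Consider the method of Guermond and Popov on any shape-regular sequence of meshes with $h_k\to0$ and $\Delta t_k\to0$, or the artificial viscosity method with any $\epsilon_k\to0$. There is a continuous datum, arbitrarily close to $U_*$, for which one of the following holds:*

*(i) the method is not stable;*

*(ii) the approximations have two different limit points, both continuous solutions that conserve entropy.*

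*Proof.* Suppose the method is stable for every datum in $\mathcal B$. By Lemmas 2.5 and 2.3, it converges to the regular solution whenever there is one. Apply Theorem 6.2. ∎

**Remark 6.4 (Averaging).** If the $S_k$ are defined on all of $\mathcal B$ and satisfy the hypotheses of Theorem 6.2, so do the Cesàro means $k^{-1}(S_1+\dots+S_k)$. Averaging over meshes therefore does not restore convergence of the whole sequence for all data.

## 7. Concluding remarks

For the Euler equations in two or more dimensions, no weakly continuous method converges to an admissible solution for all continuous data near a constant state. The obstruction is independent of the order of accuracy and of the mesh, and the two limits in Theorem 6.2 contain no shocks. A convergence theorem for such a method must therefore restrict the data further or be limited to subsequences.

The results have three limitations. In Theorem 6.3 we have not excluded alternative (i), which would require a bound on the approximations in the maximum norm. The transverse velocity of the datum is continuous, but its modulus of continuity depends on the method. Finally, initialization by point values is not weakly continuous and is not covered. Whether the inviscid limit of the Navier–Stokes–Fourier equations fails in the same way is left open.
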